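\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\Cat}{\mathcal C}
\newcommand{\na}{\nabla}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fl}{\operatorname{Flux}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{AAA}{Theorem A}
\newtheorem*{BBB}{Theorem B}
\newtheorem*{CCC}{Theorem C}
\numberwithin{equation}{section}

\title[A total curvature gap for anisotropic minimal surfaces]{A total curvature gap for embedded anisotropic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification. Primary 53A10, 49Q05, 35B05.\\
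Keywords: Elliptic integrand, anisotropic catenoid, finite total curvature, support function, nodal sets.}

\begin{document}

\begin{abstract}
We classify the complete embedded stationary surfaces of total absolute curvature less than $12\pi$ for an arbitrary smooth elliptic surface energy
\[
\int_M F(N)\,dA
\]
in $\R^3$. They are the planes and, up to translation and scaling, one catenoid for each axis. The constant $12\pi$ is optimal for the area functional. We also show that there are no embedded examples of finite total curvature and genus zero with three, four or five ends. The integrand need not be even, symmetric or close to the area, so moving planes, the monotonicity formula and the classical Weierstrass representation are unavailable. Two tools replace them. The first is a bound on the vertices of nodal sets of support functions, which follows from Minkowski's inequality for mixed volumes. The second is a map, built from the conservation of force, which is a branched covering of the sphere with only odd local degrees.
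\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the stationary points of the surface energy
\begin{equation}\label{energy}
\mathcal F(M)=\int_M F(N)\,dA,
\end{equation}
where $X:M\to\R^3$ is a smooth immersion of a connected surface with unit normal $N$. The integrand satisfies
\begin{equation}\label{F}
\left\{
\begin{array}{l}
F\in C^\infty(\R^3\setminus\{0\}),\quad F>0,\quad F(t\nu)=tF(\nu)\ \text{ for } t>0,\\[2pt]
A_F(\nu):=D^2F(\nu)|_{\nu^\perp}\ \text{ is positive definite for every }\nu\in\Sp^2.
\end{array}
\right.
\end{equation}
Such energies describe interfaces whose surface tension depends on direction. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\tr\big(A_F(N)\,dN\big)=0,
\end{equation}
and its solutions are called $F$-minimal. They have Gauss curvature $K\le0$. By total curvature we mean $\int_M|K|\,dA$.

For the area, $F(\nu)=|\nu|$, the plane and the catenoid are the only complete embedded minimal surfaces of total curvature less than $12\pi$ \cite{JM,Schoen}. We ask whether this rigidity depends on the rotational invariance of the area, or only on ellipticity. We prove that it holds for \emph{every} integrand satisfying \eqref{F}.

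\medskip
We first identify the model surfaces. For general $F$ they cannot be found by reducing \eqref{EL} to an ordinary differential equation.

\begin{AAA}
For every $e\in\Sp^2$ there is a properly embedded $F$-minimal annulus $\Cat_e$ whose Gauss map is a diffeomorphism onto $\Sp^2\setminus\{\pm e\}$. Every complete embedded $F$-minimal annulus of finite total curvature has the form $\lambda\Cat_e+b$ with $e\in\Sp^2$, $\lambda\in\R\setminus\{0\}$ and $b\in\R^3$.
\end{AAA}

We call these surfaces $F$-catenoids. Here the map $x\mapsto\lambda x+b$ is understood to leave the normal unchanged, also when $\lambda<0$.

The flux of a closed curve $\gamma$ on an $F$-minimal surface is
\begin{equation}\label{flux}
\Fl(\gamma)=\int_\gamma \na F(N)\times dX .
\end{equation}
It depends only on the homology class of $\gamma$. The ends of a complete embedded $F$-minimal surface of finite total curvature have parallel limit tangent planes. We say that the surface has \emph{vertical flux} if all the vectors \eqref{flux} are orthogonal to these planes.

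\begin{BBB}
Let $M$ be a complete embedded $F$-minimal surface of finite total curvature with at most five ends. If $M$ has genus zero, or more generally if it has any genus and vertical flux, then $M$ is a plane or an $F$-catenoid.
\end{BBB}

Our main result makes no assumption on the flux or the topology.

\begin{CCC}
Let $M$ be a complete embedded $F$-minimal surface with
\[
\int_M|K|\,dA<12\pi .
\]
Then $M$ is a plane or an $F$-catenoid. In particular, there is no complete embedded $F$-minimal surface of finite total curvature with genus one and two ends.
\end{CCC}

The constant $12\pi$ cannot be increased, since it is the total curvature of Costa's embedded minimal surface \cite{Costa,HM}.

The proofs of Theorems A and C take place on the Gauss sphere. There the support function $h=X\cdot N$ solves a linear equation $\LL h=0$, whose operator is that of the mixed volume with the Wulff shape. By a theorem of Hilbert this operator has index one. It follows that a solution with two poles has at most three nodal domains. A double point of $\Cat_e$ would produce a fourth. On a two-ended surface of genus one, so would the difference of the two branches of $h$.

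For Theorem B we integrate the horizontal part of the closed form $(\na F(N)-\na F(e))\times dX$, where $e$ is a limit normal. The convexity of $F$ makes the primitive a branched covering of the sphere. All its local degrees turn out to be odd, so its degree cannot be two.

\subsection*{Related works}
For the area, Jorge and Meeks \cite{JM} excluded embedded surfaces of genus zero with three, four or five ends. Schoen \cite{Schoen} characterized the catenoid among two-ended surfaces of any genus, by moving planes. L\'opez and Ros \cite{LR} treated genus zero with any number of ends, and P\'erez and Ros \cite{PR} treated vertical flux. These last two papers deform the Weierstrass data. For the area, the maps in Section \ref{sec-B} are essentially the primitives of the two holomorphic forms which that deformation rescales.

We do \emph{not} obtain the full anisotropic versions of the theorems of Schoen and of L\'opez and Ros. Two-ended surfaces of genus at least two, and surfaces of genus zero with at least six ends, are left open.

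The study of \eqref{EL} through its quasiconformal Gauss map goes back to Jenkins \cite{Jenkins}. Koiso and Palmer \cite{KP1,KP2} constructed catenoids when the Wulff shape is rotationally symmetric or has homothetic parallel sections. The half-space theorem is known in the anisotropic setting, see \cite{Bergner,Yang}. On the other hand, the monotonicity formula in its classical form is special to the area and its linear images \cite{Allard}. Recent global results, such as the Bernstein theorem of De Rosa, Halavati and Wang \cite{DHW}, assume a bound on the ellipticity ratio. We know of no earlier version of Theorems B and C for general integrands.

Two of our devices have classical antecedents. Nodal domains of Jacobi fields were used by Choe \cite{Choe} and by Montiel and Ros \cite{MR} to estimate the index of minimal surfaces. Adding and subtracting branches of the support function is the sum operation on minimal surfaces studied by Rosenberg and Toubiana \cite{RT}.

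\smallskip
Section \ref{sec-not} fixes the notation, and Section \ref{sec-nodal} contains the bound on nodal sets. In Section \ref{sec-local} we describe the surface near its points and its ends. Theorems A, B and C are proved in Sections \ref{sec-A}, \ref{sec-B} and \ref{sec-C}. The known results that we use are stated in the Appendix.

\section{Notation}\label{sec-not}
For a function $\phi$ on an open subset of $\Sp^2$ we put
\[
\XX_\phi(\nu)=\na\phi(\nu)+\phi(\nu)\nu,\qquad A_\phi=\na^2\phi+\phi\, I,
\]
where the derivatives are taken on the sphere. Then $d\XX_\phi=A_\phi$. We call $\phi$ linear if $\phi(\nu)=b\cdot\nu$ for some $b\in\R^3$, in which case $\XX_\phi\equiv b$.

For $\phi=F$ this notation agrees with \eqref{F}. We write $\xi=\XX_F$, which is the Euclidean gradient of $F$. The map $\xi$ is the inverse Gauss map of a strictly convex surface, the Wulff shape. Hence
\begin{equation}\label{convex}
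\xi(\mu)\cdot\nu<F(\nu)=\xi(\nu)\cdot\nu\qquad\text{for }\mu,\nu\in\Sp^2,\ \mu\ne\nu .
\end{equation}

We identify $T_pM$ with $N(p)^\perp$. In a principal frame \eqref{EL} reads $a_1\kappa_1+a_2\kappa_2=0$, with $a_1,a_2$ between two positive constants. Therefore
\begin{equation}\label{qc}
K\le0,\qquad |dN|^2\le C|K| .
\end{equation}
For a positive orthonormal tangent frame $e_1,e_2$ we have
\[
d\big(\xi(N)\times dX\big)(e_1,e_2)=A_FdN(e_1)\times e_2-A_FdN(e_2)\times e_1=\tr(A_F\,dN)\,N .
\]
Thus the form in \eqref{flux} is closed on an $F$-minimal surface.

When Cartesian coordinates have been chosen we write $v=(v',v_3)$ with $v'\in\R^2$. The conditions \eqref{F} hold in every such coordinate system.

\section{Nodal sets of support functions}\label{sec-nodal}
Define
\[
\LL\phi=\tr\big(\cof(A_F)A_\phi\big)=\operatorname{div}\big(\cof(A_F)\na\phi\big)+(\tr A_F)\,\phi .
\]
The two expressions agree because $A_F$ is a Codazzi tensor, so that its cofactor matrix is divergence free. The operator $\LL$ is elliptic and symmetric. The quadratic form of $-\LL$ is
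\[
Q(\phi)=\int_{\Sp^2}\langle\cof(A_F)\na\phi,\na\phi\rangle-(\tr A_F)\,\phi^2 .
\]

Near a point with $K\neq0$ we may parametrize a surface by its normal $\nu$. Put $h=X\cdot\nu$. Then $X=\XX_h$ and $dN=A_h^{-1}$. For symmetric $2\times2$ matrices $\tr(A\cof B)=\tr(B\cof A)$, so \eqref{EL} is equivalent to
\begin{equation}\label{Lh}
\LL h=0 .
\end{equation}
Conversely, let $h$ solve \eqref{Lh}. Since $\cof A_F$ is positive definite, $\det A_h<0$ wherever $A_h\ne0$. At such points $\XX_h$ is an $F$-minimal immersion with normal $\nu$.

In the next lemma a finite graph may have components which are circles. Only points of valence at least three are counted as vertices, and there are no points of valence less than two.

\begin{lem}\label{lem-nodal}
Let $V\ge0$ be locally Lipschitz on $\Sp^2\setminus\{\pm e\}$ and positive in punctured neighbourhoods of $\pm e$. Suppose that $V$ is smooth with $\LL V=0$ in $\{V>0\}$. Then $\Sp^2\setminus\{V=0\}$ has at most three components. If $\{V=0\}$ is a finite graph with vertices of valences $m_1,\dots,m_n$, then
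\begin{equation}\label{valence}
\sum_{j=1}^n(m_j-2)\le2 .
\end{equation}
\end{lem}

\begin{proof}
Suppose there are at least four components. Then two of them, $\Omega_1$ and $\Omega_2$, contain neither $e$ nor $-e$. Their closures also avoid $\pm e$. The functions $\phi_i=V\chi_{\Omega_i}$ are therefore Lipschitz on $\Sp^2$.

For $t>0$ the function $(\phi_i-t)^+$ has compact support in $\Omega_i$. Testing $\LL V=0$ with it and letting $t\to0$ gives $Q(\phi_i)=0$. Since $\Omega_1\cap\Omega_2=\emptyset$, the form $Q$ vanishes on the two-dimensional space spanned by $\phi_1$ and $\phi_2$.

Choose $\phi\neq0$ in this space with $\int\phi\det A_F=0$. By Proposition \ref{prop-Hilbert}, $\phi$ is linear. This is impossible, because $\phi$ vanishes near $e$.

For the last assertion we may assume $n\ge1$. The graph has $E=\frac12\sum m_j$ edges joining vertices, and $c\ge1$ components. By Euler's formula its complement has
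\[
1+c+E-n\ \ge\ 2+\tfrac12\sum_{j}(m_j-2)
\]
components. This number is at most three, which is \eqref{valence}.
\end{proof}

\section{The structure of surfaces of finite total curvature}\label{sec-local}
In this section $M$ is a complete embedded $F$-minimal surface of finite total curvature which is not a plane.

By \eqref{qc}, Proposition \ref{prop-White} applies. Thus $M$ is a closed surface $\overline M$ of genus $g$ with $r\geq1$ points removed, which we call the ends, and $N$ extends continuously to $\overline M$. The normals at the ends equal $\pm e$ for one unit vector $e$, and they alternate. If $r_\pm$ denotes the number of ends with normal $\pm e$, then
\begin{equation}\label{alternate}
r_++r_-=r,\qquad |r_+-r_-|\le1 .
\end{equation}

\subsection{Adapted coordinates}
Let $p\in\overline M$, and choose Cartesian coordinates with $N(p)=(0,0,1)$. If $p\in M$ we also take $X(p)=0$. Near $p$ the surface is a graph $x_3=u(x)$ with upward normal. Here $x$ ranges over a neighbourhood of $0$ if $p\in M$, and over the exterior of a disk if $p$ is an end. In both cases $\na u\to0$ at $p$.

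With $f(q)=F(-q,1)$, equation \eqref{EL} becomes
\begin{equation}\label{graph}
f_{ij}(\na u)\,u_{ij}=0 .
\end{equation}
Put
\begin{equation}\label{coord}
B=\big(D^2f(0)\big)^{1/2},\qquad x=By,\qquad z=y_1+iy_2,\qquad U(y)=u(By),\qquad w=\partial_zU .
\end{equation}
Then $2\bar w=\na U=B\na u$ is a smooth coordinate for $N$ near $N(p)$. By \eqref{graph},
\begin{equation}\label{almost}
4|w_{\bar z}|=|\Delta U|\le C|w|\,|D^2U| .
\end{equation}

No open piece of $M$ is planar. Indeed, at a limit of points near which $M$ lies in a given plane, the function $u$ vanishes to infinite order. By Proposition \ref{prop-HW} the set of such points is closed as well as open.

\begin{lem}\label{lem-local}
The map $N:\overline M\to\Sp^2$ is a branched covering. Let $k\ge1$ be its local degree at $p$. There are $c\in\mathbb C\setminus\{0\}$ and $\delta>0$ such that
\begin{itemize}
\item[(i)] if $p\in M$, then $w=cz^k+O(|z|^{k+1})$, and $K(p)\ne0$ if and only if $k=1$;
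\item[(ii)] if $p$ is an end, then $w=cz^{-k}\big(1+O(|z|^{-\delta})\big)$.
\end{itemize}
At an end with $k=1$ the number $c$ is real and $U=2c\log|z|+O(1)$. At an end with $k\ge2$ there is $b\in\R$ such that
\begin{equation}\label{planar}
U=b+\Re\Big(\frac{2c}{1-k}\,z^{1-k}\Big)+o(|z|^{1-k}).
\end{equation}
\end{lem}

\begin{proof}
Since $|D^2U|\le C(|w_z|+|w_{\bar z}|)$ and $w\to0$, inequality \eqref{almost} gives $|w_{\bar z}|\le\frac12|w_z|$ near $p$. By Proposition \ref{prop-qr}(i), $w$ is a nonconstant quasiregular function of $z$, or of $\zeta=1/z$ at an end, in a full neighbourhood of $0$. Hence $N$ is a branched covering. Its local degree at $p$ is the winding number of $w$ on small circles in this variable. It therefore suffices to prove the expansions for some integer $k\ge1$.

If $p\in M$, the first nonzero Taylor polynomial of $U$ is harmonic by Proposition \ref{prop-HW}, and it has some degree $k+1\ge2$. This gives (i).

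Let $p$ be an end. Quasiregular maps are H\"older continuous, so $|w|\le C|z|^{-\alpha}$ for some $\alpha\in(0,1)$. Apply the interior $C^{1,\beta}$ estimate and the Schauder estimate \cite[Chapters 12 and 6]{GT} to \eqref{graph}, on disks of radius comparable to $|z|$. We get $|D^2U|\le C|z|^{-1-\alpha}$. Now \eqref{almost} yields
\[
|w_{\bar\zeta}|=|z|^2|w_{\bar z}|\le C|\zeta|^{\alpha-1}|w| .
\]
The coefficient lies in $L^s$ for some $s>2$, so Proposition \ref{prop-qr}(ii) gives (ii).

Finally, $dU=2\Re(w\,dz)$. If $k=1$, integration over large circles shows that $\Re(2\pi ic)=0$, so $c$ is real. The expansions of $U$ follow by integration.
\end{proof}

We call an end \emph{logarithmic} if $k=1$ and \emph{planar} if $k\ge2$.

\subsection{Degree and flux}
Let $d\ge1$ be the number of sheets of $N:\overline M\to\Sp^2$. The first identity below is the formula of Jorge and Meeks \cite{JM}.

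\begin{lem}\label{lem-degree}
We have $d=g+r-1$ and $\int_M|K|\,dA=4\pi d$.
\end{lem}

\begin{proof}
The second identity is the area formula. For the first, choose a unit vector $a\neq\pm e$ such that $\pm a$ are not branch values of $N$. The function $X\cdot a$ has $2d$ critical points on $M$, and all are nondegenerate saddles. In the graph coordinates of an end its differential tends to a nonzero constant covector. Hence its gradient has index $2$ at the puncture. The Poincar\'e--Hopf theorem gives $2r-2d=2-2g$.
\end{proof}

We shall need an expansion of the flux form near a point $p\in\overline M$. Use the adapted coordinates, and put $\eta=\xi(N)-\xi(N(p))$ and $q=\na u$. Euler's identity gives $\xi(N)=(-\na f(q),\,f(q)-q\cdot\na f(q))$. Hence
\begin{equation}\label{eta}
\eta'=-B^2q+O(|q|^2),\qquad \eta_3=-\tfrac12|Bq|^2+O(|q|^3).
\end{equation}

\begin{lem}\label{lem-flux}
The flux of a loop around an end is parallel to $e$. It is nonzero if and only if the end is logarithmic. At least two ends are logarithmic.
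\end{lem}

\begin{proof}
Since $dX$ is exact, the flux around the end is $\int_{|z|=R}\eta\times dX$ for every large $R$. By \eqref{eta} and $dX_3=q\cdot dx$, the horizontal part of the integrand is $O(R^{-2})|dz|$. So the horizontal flux vanishes. The vertical part is
\[
\int_{|z|=R}\eta_1\,dx_2-\eta_2\,dx_1=-\det B\int_{|z|=R}\frac{\partial U}{\partial |z|}\,|dz|+O(R^{-1}).
\]
This tends to $-4\pi c\det B\neq0$ if $k=1$, and to $0$ if $k\ge2$.

The fluxes of the ends add up to zero, so there cannot be exactly one logarithmic end. Suppose there is none. Then $X\cdot e$ extends continuously to $\overline M$ and attains its maximum at some point $p$, where $N(p)=\pm e$. By Lemma \ref{lem-local}(i) or \eqref{planar}, the height takes values on both sides of its value at $p$. This is a contradiction.
\end{proof}

\section{Proof of Theorem A}\label{sec-A}
\subsection{Existence}
The measure $\delta_e+\delta_{-e}$ annihilates the linear functions, which form the kernel of $\LL$ by Proposition \ref{prop-Hilbert}. By the Fredholm alternative there is a distribution $h_e$ on $\Sp^2$, unique up to a linear function, with
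\begin{equation}\label{green}
\LL h_e=\delta_e+\delta_{-e}.
\end{equation}
It is smooth away from $\pm e$. Near each of these points it is a fundamental solution of a second order elliptic operator in two variables. It therefore has a logarithmic singularity, and $h_e\to-\infty$ there.

Put $X=\XX_{h_e}$ on $\Sp^2\setminus\{\pm e\}$. Since $|X|\ge|h_e|$, this map is proper. We claim that it is an injective immersion.

Fix $b\in\R^3$ and let $\phi=h_e-b\cdot\nu$. Then $X(\nu)=b$ if and only if $\phi(\nu)=0$ and $\na\phi(\nu)=0$. The zero set of $\phi$ is a compact subset of $\Sp^2\setminus\{\pm e\}$. By Proposition \ref{prop-HW} it is a finite graph. Its vertices are the points of $X^{-1}(b)$, and a zero of order $n_j\ge2$ has valence $2n_j$. Lemma \ref{lem-nodal} with $V=|\phi|$ gives
\[
\sum_j(n_j-1)\le1 .
\]
So $X^{-1}(b)$ has at most one point, and at this point $A_{h_e}=\na^2\phi\ne0$. Since $b$ is arbitrary, $X$ is injective and $A_{h_e}$ never vanishes.

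By the remark after \eqref{Lh}, $X$ is an $F$-minimal immersion with Gauss map $N(\nu)=\nu$. Its image is the required surface $\Cat_e$.

\subsection{Uniqueness}
Let $M$ be a complete embedded $F$-minimal annulus of finite total curvature. Then $g=0$ and $r=2$, so $d=1$ by Lemma \ref{lem-degree}. By \eqref{alternate} and Lemma \ref{lem-local}, $N$ is a diffeomorphism from $M$ onto $\Sp^2\setminus\{\pm e\}$.

The support function $h$ solves $\LL h=0$ on this set. Lemma \ref{lem-local}(ii) with $k=1$ gives
\[
\big(h^2+|\na h|^2\big)^{1/2}=|X|\le \frac{C}{\dist(\nu,\{\pm e\})} .
\]
Hence $h\in W^{1,3/2}(\Sp^2)$, and $\LL h\in W^{-1,3/2}(\Sp^2)$ is supported in $\{\pm e\}$. Such a distribution contains no derivatives of Dirac masses, so $\LL h=\lambda\delta_e+\mu\delta_{-e}$. Testing with the function $e\cdot\nu$ gives $\lambda=\mu$.

By \eqref{green}, $h=\lambda h_e+b\cdot\nu$ for some $b\in\R^3$. Consequently $X=\XX_h=\lambda\XX_{h_e}+b$, and $\lambda\ne0$ because $X$ is not constant. \qed

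\section{Proof of Theorem B}\label{sec-B}
\subsection{A covering with odd local degrees}
Let $M$ be as in Section \ref{sec-local}, and choose coordinates with $e=(0,0,1)$. Put $\eta=\xi(N)-\xi(e)$ on all of $M$, and consider the $\R^2$-valued form
\begin{equation}\label{omega}
\omega=\eta_3\,dX'-\eta'\,dX_3 .
\end{equation}
The horizontal part of $\eta\times dX$ is $e\times\omega$. Hence $\omega$ is closed, and it is exact if and only if $M$ has vertical flux.

\begin{prop}\label{prop-odd}
Suppose that $M$ has vertical flux, and let $Z:M\to\R^2$ satisfy $dZ=\omega$. Then $Z$ extends to a branched covering $\overline M\to\R^2\cup\{\infty\}$ with $r_-$ sheets. Its local degree at every point is odd.
\end{prop}

\begin{proof}
We examine the four kinds of points of $\overline M$.

\smallskip
{\bf Case 1:} $p\in M$ and $N(p)\ne e$. Let $e_1,e_2$ be a positive orthonormal tangent frame. Since $(\eta\times e_1)\times(\eta\times e_2)=(\eta\cdot N)\,\eta$, we have
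\[
\det dZ=(\eta\cdot N)(\eta\cdot e)=\big(F(N)-\xi(e)\cdot N\big)\big(\xi(N)\cdot e-F(e)\big).
\]
This is negative by \eqref{convex}. So $Z$ is a local diffeomorphism at $p$.

\smallskip
{\bf Case 2:} $p\in M$ and $N(p)=e$. We use the coordinates \eqref{coord}. By \eqref{eta},
\[
B^{-1}\omega=\na U\,dU-\tfrac12|\na U|^2\,dy+O(|w|^3)|dz| .
\]
Identify $\R^2$ with $\mathbb C$, and let $\widetilde Z$ be the complex conjugate of $B^{-1}Z$. Since $\na U=2\bar w$ and $dU=w\,dz+\bar w\,d\bar z$, this becomes
\begin{equation}\label{square}
d\widetilde Z=2w^2\,dz+O(|w|^3)|dz| .
\end{equation}
Lemma \ref{lem-local}(i) now gives
\[
\widetilde Z-\widetilde Z(p)=\frac{2c^2}{2k+1}\,z^{2k+1}(1+o(1)).
\]

\smallskip
{\bf Case 3:} $p$ is an end with normal $e$. Formula \eqref{square} holds here too. By Lemma \ref{lem-local}(ii), $|d\widetilde Z|\le C|z|^{-2}$, so $\widetilde Z$ has a finite limit $\widetilde Z(p)$. Integrating along rays to infinity we find
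\[
\widetilde Z-\widetilde Z(p)=\frac{2c^2}{1-2k}\,z^{-(2k-1)}(1+o(1)).
\]

\smallskip
{\bf Case 4:} $p$ is an end with normal $-e$. The end is a graph over the exterior of a disk in the $x$-plane, and $dX_3=o(1)|dx|$. The vector $\eta$ is bounded and $\eta_3\to-F(-e)-F(e)$. Hence
\[
Z=-\big(F(e)+F(-e)\big)\,x+o(|x|).
\]

\smallskip
Thus $Z$ extends continuously to $\overline M$. It is a local homeomorphism outside the finite set $S$ of points in Cases 2--4, and each point of $S$ is isolated in its fibre. Over the complement of $Z(S)$ it is a proper local homeomorphism, hence a finite covering. So $Z$ is a branched covering.

Its local degrees are the absolute values of the winding numbers read off above. They are $1$, $2k+1$, $2k-1$ and $1$ in the four cases. The fibre over $\infty$ consists of the $r_-$ points of Case 4, so there are $r_-$ sheets.
\end{proof}

\subsection{Conclusion}
Let $M$ be as in Theorem B, and suppose it is not a plane. If $g=0$, the loops around the ends generate the homology of $M$. The flux is then vertical by Lemma \ref{lem-flux}. So Proposition \ref{prop-odd} applies under either hypothesis.

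Suppose $r_-\le2$. Every local degree of $Z$ is odd and at most $r_-$, hence equal to one. So $Z$ is an unbranched covering of the sphere by the connected surface $\overline M$, and therefore a homeomorphism. The same argument applies with $-e$ in place of $e$. Thus, for either sign,
\begin{equation}\label{not-two}
r_\pm\le2\quad\Longrightarrow\quad r_\pm=1\ \text{ and }\ g=0 .
\end{equation}

If $r\in\{3,4,5\}$, then one of $r_+,r_-$ equals $2$ by \eqref{alternate}. This contradicts \eqref{not-two}. Since $r\ge2$ by Lemma \ref{lem-flux}, we have $r=2$, and \eqref{not-two} gives $g=0$. By Theorem A, $M$ is an $F$-catenoid. \qed

\section{Proof of Theorem C}\label{sec-C}
\subsection{Reduction to the twice punctured torus}
Let $M$ be as in Theorem C, and suppose it is not a plane. Lemmas \ref{lem-degree} and \ref{lem-flux} give $g+r\le3$ and $r\ge2$. If $g=0$, Theorem B applies. It remains to exclude
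\[
g=1,\qquad r=2,\qquad d=2 ,
\]
which we assume from now on.

The two ends have normals $e$ and $-e$. Both are logarithmic by Lemma \ref{lem-flux}, so $N$ is unbranched at them. By the Riemann--Hurwitz formula the double covering $N:\overline M\to\Sp^2$ has four branch points $p_1,\dots,p_4$. They lie in $M$, and their images $\nu_1,\dots,\nu_4$ are distinct and different from $\pm e$.

\subsection{The difference of the two branches}
Let $\tau$ be the involution of $\overline M$ which exchanges the sheets of $N$. Its fixed points are $p_1,\dots,p_4$. On $\overline M\setminus N^{-1}(\{\pm e\})$ define
\[
v=(X-X\circ\tau)\cdot N .
\]
This function does not depend on the choice of origin, and $v\circ\tau=-v$. Hence $|v|=V\circ N$ for a continuous function $V\ge0$ on $\Sp^2\setminus\{\pm e\}$.

\begin{lem}\label{lem-V}
The function $V$ satisfies the hypotheses of Lemma \ref{lem-nodal}. Its zero set is a finite graph whose vertices are $\nu_1,\dots,\nu_4$, each of valence three.
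\end{lem}

\begin{proof}
Near a point other than $\pm e,\nu_1,\dots,\nu_4$, the two local inverses of $N$ give two support functions $h_1,h_2$. Both solve \eqref{Lh}, and $V=|h_1-h_2|$. Thus $\LL V=0$ where $V>0$. Moreover
\begin{equation}\label{chord}
(h_1-h_2)^2+|\na(h_1-h_2)|^2=|X-X\circ\tau|^2 .
\end{equation}
The right side is bounded over compact subsets of $\Sp^2\setminus\{\pm e\}$. So $V$ is locally Lipschitz there, including near the $\nu_j$. Since $M$ is embedded, the right side of \eqref{chord} is positive away from the branch points. Hence $\{V=0\}$ is a smooth curve away from the $\nu_j$.

The fibre of $N$ over $e$ consists of one end and one point of $M$. Near the latter $X\cdot N$ is bounded. At the end, Lemma \ref{lem-local} gives
\[
X\cdot N=\frac{U-y\cdot\na U}{\sqrt{1+|\na u|^2}}=2c\log|z|+O(1),\qquad c\ne0 .
\]
So $V\to\infty$ at $e$, and likewise at $-e$. In particular $\{V=0\}$ is compact.

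It remains to describe the zero set near $\nu_j$. Use the adapted coordinates at $p_j$, where $k=2$. Since $U$ is smooth, $w=cz^2(1+\rho)$ with $\rho=O(|z|)$ and $D\rho=O(1)$. Put $\psi=z\sqrt{1+\rho}$. Then
\[
w=c\psi^2,\qquad \psi=z+O(|z|^2),\qquad D\psi=I+O(|z|).
\]
Thus $\psi$ is a $C^1$ coordinate near $p_j$. Since $w$ determines $N$, the involution $\tau$ is the map $\psi\mapsto-\psi$.

The Taylor expansion of $U$ begins with $\frac23\Re(cz^3)$. Therefore
\[
G:=U-y\cdot\na U=-\tfrac43\Re(c\psi^3)+O(|\psi|^4),
\]
and the gradient of the remainder is $O(|\psi|^3)$. The factor $W=\sqrt{1+|\na u|^2}$ is invariant under $\tau$, so
\[
Wv=G(\psi)-G(-\psi)=-\tfrac83\Re(c\psi^3)+O(|\psi|^4),
\]
with the same bound for the gradient of the remainder.

Write $\psi=te^{i\theta}$. As $t\to0$, the function $t^{-3}Wv$ converges to $-\frac83\Re(ce^{3i\theta})$ in $C^1$ with respect to $\theta$. So $v$ has exactly six simple zeros on each small circle $|\psi|=t$, and these zeros form six arcs issuing from $p_j$. The involution exchanges opposite arcs. Their images under $N$ are therefore three arcs issuing from $\nu_j$.
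\end{proof}

\subsection{Conclusion}
By Lemma \ref{lem-V}, the zero set of $V$ satisfies
\[
\sum_{j}(m_j-2)=4 .
\]
This contradicts \eqref{valence}. Hence the case $g=1$, $r=2$ does not occur, and $M$ is an $F$-catenoid. The last assertion of Theorem C follows, since by Lemma \ref{lem-degree} a surface with $g=1$ and $r=2$ would have total curvature $8\pi$. \qed

\section{Appendix}
We collect the known results used above. The first is Hilbert's form of Minkowski's quadratic inequality for mixed volumes, with its equality case. See \cite[Chapter 19]{Hilbert} and \cite[\S52]{BF}.

\begin{prop}\label{prop-Hilbert}
Let $F$ satisfy \eqref{F}. If $\phi\in H^1(\Sp^2)$ and $\int_{\Sp^2}\phi\det A_F=0$, then $Q(\phi)\ge0$, with equality if and only if $\phi$ is linear. The kernel of $\LL$ consists of the linear functions.
\end{prop}

The second describes the zeros of solutions in two variables \cite{HW,Cheng}.

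\begin{prop}\label{prop-HW}
Let $\phi\not\equiv0$ solve a homogeneous linear second order elliptic equation with smooth coefficients on a connected surface. Then every zero of $\phi$ has finite order $n$. The Taylor polynomial of degree $n$ at this point is annihilated by the principal part of the operator frozen there. Near the point, the zero set consists of $2n$ arcs issuing from it. The zeros of order at least two are isolated.
\end{prop}

The next statement combines Huber's theorem \cite{Huber}, White's theorem on properness and the extension of the Gauss map \cite{White}, and the description by Jorge and Meeks \cite{JM} of ends at which the Gauss map has a limit. It does not assume minimality.

\begin{prop}\label{prop-White}
Let $M$ be a complete connected oriented surface immersed in $\R^3$, with $K\le0$ and $\int_M|dN|^2\,dA<\infty$. Then $M$ is diffeomorphic to a closed surface with finitely many points removed. The immersion is proper, and $N$ extends continuously to the punctures.

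If $M$ is embedded, the limit tangent planes of the ends are parallel. Outside a compact set, $M$ consists of one graph for each end, defined over the exterior of a disk in such a plane, with gradient tending to zero.
\end{prop}

In the embedded case these graphs are ordered by height. A connected properly embedded surface separates $\R^3$ into two components, and $N$ points into one of them. Hence consecutive graphs have opposite limit normals, which gives \eqref{alternate}.

Finally we recall two facts from the function theory of the plane. For (i) see \cite{AIM}. Part (ii) is the similarity principle \cite{Vekua}.

\begin{prop}\label{prop-qr}
Let $w\not\equiv0$ be a smooth complex function on a punctured disk $0<|\zeta|<R$, with $w\to0$ as $\zeta\to0$.
\begin{itemize}
\item[(i)] If $|w_{\bar\zeta}|\le\frac12|w_\zeta|$, then $w$ extends to a quasiregular map of the disk. In particular it is locally H\"older continuous, and it is a holomorphic function composed with a homeomorphism.
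\item[(ii)] If $|w_{\bar\zeta}|\le a|w|$ with $a\in L^s$ for some $s>2$, then $w=e^{\sigma}\Phi$, where $\sigma$ is H\"older continuous and $\Phi$ is holomorphic in the disk. In particular $w=c\,\zeta^k(1+O(|\zeta|^\delta))$ for some $c\neq0$, some integer $k\ge1$ and some $\delta>0$.
\end{itemize}
\end{prop}

\end{document}
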